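\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Coo}{C_0^\infty}
\newcommand{\nb}{\nabla_{\mathrm b}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{asm}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=9mm}

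\begin{document}

\title{Sharp relaxation rates for strongly pinned oscillator chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast a chain of $N\ge3$ oscillators with harmonic coupling, smooth pinning of order $|q|^{2k}$, $k>1$, and Langevin baths at both ends returns to equilibrium. With $n=\lfloor (N-1)/2\rfloor$, the generator has compact resolvent if and only if $k<2n/(2n-1)$, and relaxation is exponential if and only if $k\le 2n/(2n-1)$. For larger $k$, we prove upper and lower bounds of the form $\exp(-ct^{k/(2n(k-1))})$. This confirms, for chains of every length, the picture suggested by a formal computation of Hairer and Mattingly.

Below the threshold we also obtain a unique, exponentially attracting steady state for arbitrary bath temperatures. Our approach realises the generator as an operator matrix with a dominant Schur complement, whose form can be tested with almost conserved quantities of the isolated chain.
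\end{abstract}

\maketitle

\section{Introduction}

Chains of oscillators in contact with heat baths are a basic model of heat conduction. We consider the Hamiltonian
\[
H(q,p)=\frac12|p|^2+U(q),\qquad U(q)=\sum_{j=1}^N V(q_j)+\frac12\sum_{j=1}^{N-1}(q_{j+1}-q_j)^2,
\]
where the pinning potential $V$ grows like $|q|^{2k}$. Baths with temperatures $T_b>0$ and friction coefficients $\gamma_b>0$ act on the sites $b\in\{1,N\}$ through
\begin{equation}\label{eq:SDE}
\dd q_j=p_j\dd t,\qquad \dd p_j=-\partial_{q_j}U\dd t+\sum_{b}\delta_{jb}\big(-\gamma_bp_b\dd t+\sqrt{2\gamma_bT_b}\dd B_b\big),
\end{equation}
with independent Brownian motions $B_b$. For models in which the coupling grows at least as fast as the pinning, existence of a steady state and exponential convergence are well understood, see \cite{EPR,EH,RBT,Car,CEHR}, and \cite{Men} for weakly anharmonic chains.

The case $k>1$, which contains the $\phi^4$ chain, is different. An oscillator of high energy is then out of resonance with its neighbours and forms a breather, which the baths barely feel. For $V(q)=|q|^{2k}/2k$, Hairer and Mattingly \cite{HM} proved that a steady state exists if $N=3$ and $k>3/2$. They also showed that, at equal temperatures, zero lies in the essential spectrum of the generator if $N=3$ and $k>2$, or if $N\ge5$ and $k>3/2$. Their formal averaging argument, supported by simulations, predicts that a breather in the middle of the chain loses energy at a rate of order $H^\theta$, where
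\begin{equation}\label{eq:theta}
\theta=1-2n\Big(1-\frac1k\Big),\qquad n=\Big\lfloor\frac{N-1}2\Big\rfloor .
\end{equation}
This suggests a transition at $\theta=0$, that is, at $k=k_n:=2n/(2n-1)$. Related results cover two oscillators \cite{Hai}, three or four rotors \cite{CEP,CE,CP}, and damped chains without noise \cite{CEW,DLS}. To our knowledge, the location of the transition and the rate of relaxation beyond it have remained open for general $N$. Nor are we aware of any $k>1$ for which long chains were known to have a spectral gap, or a steady state at unequal temperatures.

We settle the equilibrium problem for all $N\ge3$ and $k>1$. The transition occurs exactly at $k_n$, and beyond it bounded observables relax like $\exp(-ct^{1/(1-\theta)})$, see Theorem~\ref{thm:eq}. For $k<k_n$ we construct the steady state at arbitrary temperatures, and for $k=k_n$ at close temperatures, see Theorem~\ref{thm:ness}.

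Our starting point is the principle of Gerhat \cite{Ger}, see also \cite{EL}, that an operator matrix should act between spaces of test functions and distributions determined by its Schur complement. We split functions into their even and odd parts in $p$. The Schur complement of the generator is then a positive form which involves only first derivatives, namely along the Hamiltonian flow and in the two bath momenta. This has two uses. First, to detect slow relaxation it suffices to find an almost conserved quantity of the \emph{isolated} chain, without correctors for friction or noise. Second, a change of temperature becomes a bounded perturbation between the spaces involved. Similar spaces appear in \cite{AAMN} for the kinetic Fokker--Planck equation. A different Schur complement is used for Langevin dynamics in \cite{BFLS}, where the treatment of oscillator chains is proposed as a future problem.

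It remains to estimate the dissipation at high energy from both sides. From below, we use a gradient functional in the spirit of \cite{Vil,Her}, with energy dependent weights as in \cite{CGMZ}. Its coefficients solve the Lyapunov equation of the high gain observer in \cite{GHO}. From above, we construct an almost conserved quantity near a breather; see \cite{MA,Bam} for existence and stability of breathers at weak coupling. If $k$ is close to one, many neighbours of the excited site have large amplitudes, so an expansion around their rest positions is not available. We instead interpolate the period map by a Hamiltonian flow, cf.\ \cite{BG}, using finite differences as in \cite{GV}.

The results are stated in Section~\ref{sec:main}. Section~\ref{sec:Schur} sets up the operator matrix, Sections~\ref{sec:grad} and~\ref{sec:test} contain the two estimates, and Section~\ref{sec:proofs} completes the proofs.

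\subsection{Notation and preliminaries}

We write $\lesssim$, $\gtrsim$ and $\asymp$ for inequalities up to constants. These, like the positive constants $c$ and $C$, may depend on $N$, $V$, $\gamma_b$ and $T_b$. We set $\partial_b=\partial_{p_b}$ and $\nb=(\partial_{p_1},\partial_{p_N})$. The distance of the site $j$ from the baths is $d_j=\min\{j-1,N-j\}$, so that $\max_jd_j=n$. We fix a smooth non-increasing function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $\chi_\rho=\chi(H/\rho)$. Dual spaces consist of antilinear functionals. A point $\lambda$ belongs to the essential spectrum $\sigma_{\rm e2}(K)$ if there is a normalised, weakly null sequence $u_j\in\dom K$ with $(K-\lambda)u_j\to0$.

The generator of \eqref{eq:SDE} is
\[
\Ll=X+\sum_b\gamma_b(T_b\partial_b^2-p_b\partial_b),\qquad X=p\cdot\nabla_q-\nabla U\cdot\nabla_p .
\]
We have $XH=0$ and $\Ll H=\sum_b\gamma_b(T_b-p_b^2)$. For the potentials below, solutions are therefore global and define a Markov semigroup $P_t$. With $\gamma_j=0$ for $1<j<N$,
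\begin{equation}\label{eq:comm}
\partial_{p_j}\Ll=\Ll\partial_{p_j}+\partial_{q_j}-\gamma_j\partial_{p_j},\qquad
\partial_{q_j}\Ll=\Ll\partial_{q_j}-\sum_i(\partial_{q_i}\partial_{q_j}U)\,\partial_{p_i}.
\end{equation}
Hence $\Ll$, $\partial_t-\Ll$ and their formal adjoints are hypoelliptic by H\"ormander's theorem \cite{Hor}. Moreover, any two states can be joined in any time by a control acting on the first site. Indeed, one may prescribe $q_N(\cdot)$ and solve successively for $q_{N-1},\dots,q_1$. Consequently, the transition probabilities have smooth densities and charge all non-empty open sets, there is at most one invariant probability measure, and compact sets are small for $P_1$; cf.\ \cite{RBT,CEHR}.

\section{Main results}\label{sec:main}

\subsection{Assumptions and definitions}

The following is assumed throughout.

\begin{asm}\label{asm}
Let $N\ge3$ and $k>1$. Let $V\in C^\infty(\R)$ be even, $V\ge1$, and
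\[
V''(q)\ge c|q|^{2k-2}-C,\qquad |V^{(l)}(q)|\le C_l(1+|q|)^{2k-2},\qquad l\ge2. \tag*{//}
\]
\end{asm}

Up to an additive constant, this covers $(1+q^2)^k$ and all even polynomials of degree $2k$ with positive leading coefficient. It also covers $|q|^{2k}/2k$, which has to be smoothed near the origin unless $k$ is an integer. With $a=(k-1)/2k$, we have $\theta=1-4na$ and
\begin{equation}\label{eq:basic}
H\asymp1+|p|^2+|q|^{2k},\qquad \|\nabla^2U\|\lesssim H^{2a},\qquad q\cdot\nabla U\ge c|q|^{2k}-C .
\end{equation}

\begin{defi}
If $T_1=T_N=T$, let $\beta=1/T$ and let $\mu$ be the invariant probability measure proportional to $\e^{-\beta H}\dd q\dd p$. We denote by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ the norm and inner product of $\Hh=L^2(\mu)$, write $P_t=\e^{-tK}$ in $\Hh$, and set
\[
\Pi(t)=\sup\{\|P_tf-\mu(f)\|:\ \|f\|_{L^\infty}\le1\}. \tag*{//}
\]
\end{defi}

\subsection{Spectrum and rate of relaxation}

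\begin{thm}\label{thm:eq}
Let $T_1=T_N$ and $k_n=2n/(2n-1)$.
\begin{enumerate}
\item The resolvent of $K$ is compact if and only if $k<k_n$.
\item If $k\le k_n$, then $\|P_tf-\mu(f)\|\le C\e^{-ct}\|f\|$ for all $f\in\Hh$ and $t\ge0$. If $k>k_n$, then $0\in\sigma_{\rm e2}(K)$ and no such estimate holds.
\item If $k>k_n$, then
\[
\e^{-Ct^\kappa}\le\Pi(t)\le C\e^{-ct^\kappa},\qquad t\ge1,\qquad \kappa=\frac{k}{2n(k-1)} .
\]
\end{enumerate}
\end{thm}

\subsection{Non-equilibrium steady states}

\begin{thm}\label{thm:ness}
\begin{enumerate}
\item Let $k<k_n$ and $T_1,T_N>0$. Then \eqref{eq:SDE} has a unique invariant probability measure $\pi$. There is $\delta>0$ such that $\e^{\delta H/2}\in L^1(\pi)$ and
\[
\|P_t(x,\cdot)-\pi\|_{\rm TV}\le C\e^{\delta H(x)-ct},\qquad x\in\R^{2N},\quad t\ge0 .
\]
\item Let $k=k_n$ and $T_1>0$. If $|T_N-T_1|$ is sufficiently small, then \eqref{eq:SDE} has a unique invariant probability measure.
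\end{enumerate}
\end{thm}

\begin{rem}
The $\phi^4$ chain ($k=2$) is critical for $N=3,4$. For $N\ge5$ it relaxes like $\exp(-ct^{1/n})$. We do not prove the existence of a steady state for $T_1\ne T_N$ and $k>k_n$, which to our knowledge remains open for $N\ge4$. \hfill //
\end{rem}

\section{Realisation of matrix and Schur complement}\label{sec:Schur}

In this section $T_1=T_N=T$. On $\Coo(\R^{2N})$ we have $-\Ll=L-X$, where $X$ is skew-symmetric and
\[
L=\sum_b\gamma_bT\partial_b^*\partial_b\ge0,\qquad \partial_b^*=-\partial_b+\beta p_b .
\]
Let $\Vv=\{f\in\Hh:\nb f\in\Hh^2\}$ be the form domain of $L$. The reflection $p\mapsto-p$ splits $\Hh=\Hh_+\oplus\Hh_-$ and $\Vv=\Vv_+\oplus\Vv_-$ into even and odd functions. The operator $L$ preserves parity, whereas $X$ reverses it.

\begin{defi}
Let $\Dd_S$ be the closure of the even functions in $\Coo$ in the Hilbert space $\{f\in\Vv_+:Xf\in\Vv_-^*\}$. With $X_+=X|_{\Dd_S}$, define the bounded operators
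\begin{align*}
\Aa&=\begin{pmatrix}L&X_+^*\\-X_+&L\end{pmatrix}:\Dd_S\oplus\Vv_-\to\Dd_S^*\oplus\Vv_-^*,\\
S(\lambda)&=L+\lambda+X_+^*(L+\lambda)^{-1}X_+:\Dd_S\to\Dd_S^*,\qquad\lambda>0 .
\end{align*}
Let $\Aa_0$ be the restriction of $\Aa$ to the set of all $f$ with $\Aa f\in\Hh$. \hfill //
\end{defi}

The following is an instance of the construction in \cite[Sec.~2]{Ger}. We include the short proof.

\begin{prop}\label{prop:Schur}
We have $K=\Aa_0$ and $\re\langle Kf,f\rangle=\|L^{1/2}f\|^2$ for $f\in\dom K$. For $\lambda>0$, the resolvent $(K+\lambda)^{-1}$ extends to a bounded map $\Vv^*\to\Vv$, and
\[
\langle(K+\lambda)^{-1}g,g\rangle=\langle S(\lambda)^{-1}g,g\rangle,\qquad g\in\Hh_+ .
\]
\end{prop}

\begin{proof}
The form of $S(\lambda)$ is equivalent to the squared norm of $\Dd_S$, so $S(\lambda)$ is boundedly invertible. Hence so is $\Aa+\lambda$: the equation $(\Aa+\lambda)f=g$ is equivalent to
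\[
f_+=S(\lambda)^{-1}\big(g_+-X_+^*(L+\lambda)^{-1}g_-\big),\qquad f_-=(L+\lambda)^{-1}(g_-+X_+f_+).
\]
This gives all claims for $\Aa_0$ in place of $K$. Both operators extend $-\Ll|_{\Coo}$ and have $-1$ in their resolvent set. It thus suffices to show that $(1-\Ll)\Coo$ is dense, for which we argue as in \cite[Prop.~5.5]{HN}. If $u$ is orthogonal to this space, then $(1+L+X)u=0$ and $u$ is smooth. Testing with $\chi_\rho^2u$ and using $X\chi_\rho=0$, we find $\|\chi_\rho u\|^2\lesssim\|u\nb\chi_\rho\|^2\lesssim\rho^{-1}\|u\|^2$. Therefore $u=0$.
\end{proof}

\begin{cor}\label{cor:Schur}
\begin{enumerate}
\item If $f$ is even, Lipschitz and compactly supported with $\|f\|=1$, then
\[
\langle(K+1)^{-1}f,f\rangle\ge\big(1+\|L^{1/2}f\|^2+\|Xf\|^2\big)^{-1}.
\]
\item If $K$ is boundedly invertible on $\{f\in\Hh:\mu(f)=0\}$, then the inverses of $K$ and $K^*$ on this space extend to bounded maps $\{g\in\Vv^*:g(1)=0\}\to\Vv$.
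\end{enumerate}
\end{cor}

\begin{proof}
(i) By mollification $f\in\Dd_S$. The Cauchy--Schwarz inequality gives $1\le\langle S(1)^{-1}f,f\rangle\,(S(1)f)(f)$, and $(L+1)^{-1}\le1$ bounds the second factor.

(ii) With $Z=(K+1)^{-1}$, we have $K^{-1}=Z+Z^2+ZK^{-1}Z$ on functions of mean zero, and Proposition~\ref{prop:Schur} applies. The claim for $K^*$ follows by duality.
\end{proof}

\section{Gradient estimates}\label{sec:grad}

\subsection{A pointwise inequality}

Here the temperatures are arbitrary. For $\omega\ge1$ and $\xi=(\xi_q,\xi_p)\in\R^{2N}$, define
\[
(\mathsf D\xi)_{p_j}=\omega^{-2d_j}\xi_{p_j},\qquad(\mathsf D\xi)_{q_j}=\omega^{-2d_j-1}\xi_{q_j}.
\]
If $d_j<n$, let $j'$ be the unique neighbour of $j$ with $d_{j'}=d_j+1$. Define a nilpotent matrix $\mathsf J$ by
\[
(\mathsf Jz)_{p_j}=z_{q_j},\qquad (\mathsf Jz)_{q_j}=\begin{cases}z_{p_{j'}},&d_j<n,\\0,&d_j=n,\end{cases}
\]
and let $\mathsf Cz=(z_{p_1},z_{p_N})$. Every component of $z$ occurs in some $\mathsf C\mathsf J^lz$. Hence the symmetric matrix $\mathsf P$ given by
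\[
\mathsf Pz\cdot z=\int_0^\infty\e^{-s}|\mathsf C\e^{-s\mathsf J}z|^2\dd s
\]
is positive definite. An integration by parts shows that
\begin{equation}\label{eq:Lyap}
2\mathsf Pz\cdot\mathsf Jz=|\mathsf Cz|^2-\mathsf Pz\cdot z .
\end{equation}
We set $\Gamma(\xi,\xi')=\omega^{-1}\mathsf P\mathsf D\xi\cdot\mathsf D\xi'$ and $\Gamma(\xi)=\Gamma(\xi,\xi)$. Then
\begin{equation}\label{eq:Gamma}
\omega^{-4n}\big(|\xi_p|^2+\omega^{-2}|\xi_q|^2\big)\lesssim\omega\Gamma(\xi)\lesssim|\xi_p|^2+\omega^{-2}|\xi_q|^2 .
\end{equation}

\begin{lem}\label{lem:Bochner}
There is $\delta_0>0$ with the following property. Let $\omega\ge1$ be a smooth function of $(t,q,p)$ on an open set such that
\begin{equation}\label{eq:adm}
1+\frac{\|\nabla^2U\|+|\partial_t\omega|+|\Ll\omega|}{\omega}+\frac{|\nb\omega|^2}{\omega^2}\le\delta_0\,\omega .
\end{equation}
Then every real smooth function $f$ satisfies
\[
(\partial_t-\Ll)\Gamma(\nabla f)\le|\nb f|^2-\frac\omega2\Gamma(\nabla f)+2\Gamma\big(\nabla f,\nabla(\partial_t-\Ll)f\big).
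\]
\end{lem}

\begin{proof}
Let $\xi=\nabla f$ and write \eqref{eq:comm} as $\nabla\Ll f=\Ll\xi+\mathsf M\xi$. By the product rule,
\begin{align*}
(\partial_t-\Ll)\Gamma(\xi)={}&2\Gamma\big(\xi,\nabla(\partial_t-\Ll)f\big)+2\Gamma(\xi,\mathsf M\xi)+\big((\partial_t-\Ll)\Gamma\big)(\xi)\\
&-\sum_b\gamma_bT_b\big[2\Gamma(\partial_b\xi)+4(\partial_b\Gamma)(\xi,\partial_b\xi)\big],
\end{align*}
where derivatives of $\Gamma$ act on its coefficients. The off-diagonal entries of $\nabla^2U$ are $-1$ for neighbours and zero otherwise. Thus
\[
\mathsf D\mathsf M\mathsf D^{-1}=\omega\mathsf J+O\big(1+\|\nabla^2U\|/\omega\big),
\]
and \eqref{eq:Lyap} yields $2\Gamma(\xi,\mathsf M\xi)\le|\nb f|^2-(1-C\delta_0)\omega\Gamma(\xi)$. Next,
\[
|\omega^l(\partial_\omega^l\Gamma)(\xi,\xi')|\lesssim\Gamma(\xi)^{1/2}\Gamma(\xi')^{1/2},\qquad l=1,2 .
\]
By \eqref{eq:adm} and Young's inequality, the last two terms in the product formula are therefore bounded above by $C\delta_0\omega\Gamma(\xi)$. It remains to choose $\delta_0$ small.
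\end{proof}

For $\rho\ge2$, put $\psi=1-H/\rho$. If $\Lambda$ is large enough, independently of $\rho$ and $t_0$, then \eqref{eq:adm} holds for
\begin{equation}\label{eq:omega}
\omega=\Lambda H^a\qquad\text{and for}\qquad\omega=\Lambda\big(H^a+(t-t_0)^{-1}+\psi^{-2}\big),
\end{equation}
the latter on $\{t>t_0,\ H<\rho\}$. Indeed, $|\Ll\varphi(H)|\lesssim H(|\varphi'|+|\varphi''|)$ and $|\nb\varphi(H)|^2\lesssim H|\varphi'|^2$. So in both cases $\omega_0=\omega/\Lambda$ satisfies
\[
\|\nabla^2U\|+|\partial_t\omega_0|+|\Ll\omega_0|\lesssim\omega_0^2,\qquad|\nb\omega_0|^2\lesssim\omega_0^3 .
\]

\subsection{Integrated estimates}

Now let $T_1=T_N$ and
\[
\Qq[u]=\int H^{\theta-1}\big(|\nabla_pu|^2+H^{-2a}|\nabla_qu|^2\big)\dd\mu .
\]

\begin{lem}\label{lem:int}
For $f\in\Hh$, $r>0$ and $0\le t_0<t_0+r<t_1$,
\[
\int_{t_0+r}^{t_1}\Qq[P_tf]\dd t\le C_r\big(\|P_{t_0}f\|^2-\|P_{t_1}f\|^2\big).
\]
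\end{lem}

\begin{proof}
We may assume that $f$ is real and, by a limiting argument, that $t_0>0$. Then $P_tf$ is smooth for $t\ge t_0$. Take the second weight in \eqref{eq:omega} and extend $\Gamma(\nabla P_tf)$ by zero to $\{H\ge\rho\}$. This function is compactly supported, of class $C^{1,1}$ in $(q,p)$, and tends to zero as $t\downarrow t_0$. We integrate Lemma~\ref{lem:Bochner} against $\mu$ and in time. Together with the energy identity from Proposition~\ref{prop:Schur}, this gives
\[
\frac12\int_{t_0}^{t_1}\!\!\int_{H<\rho}\omega\Gamma(\nabla P_tf)\dd\mu\dd t\le\int_{t_0}^{t_1}\|\nb P_tf\|^2\dd t\lesssim\|P_{t_0}f\|^2-\|P_{t_1}f\|^2 .
\]
For $t\ge t_0+r$ and $H\le\rho/2$ we have $\omega\le C_rH^a$. Now use \eqref{eq:Gamma} and $4na=1-\theta$, and let $\rho\to\infty$.
\end{proof}

\begin{lem}\label{lem:Poincare}
There is a ball in $\R^{2N}$ such that every $u\in H^1_{\rm loc}$, with Lebesgue mean $c_u$ over this ball, satisfies
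\[
\int H^\theta|u-c_u|^2\dd\mu\lesssim\Qq[u].
\]
\end{lem}

\begin{proof}
Let $u$ be real and $Y=H^{\theta-1}(q\cdot\nabla_q+p\cdot\nabla_p)$. By \eqref{eq:basic}, outside some ball we have $YH\ge0$ and $\beta YH-\dive Y\gtrsim H^\theta$. Thus $Y\chi_\rho\le0$ for large $\rho$, and the divergence theorem gives
\[
\int(\beta YH-\dive Y)\chi_\rho u^2\dd\mu\le2\int\chi_\rho\,u\,Yu\dd\mu .
\]
Since $|q|\lesssim H^{1/2-a}$, the right hand side is at most $C\Qq[u]^{1/2}(\int\chi_\rho H^\theta u^2\dd\mu)^{1/2}$. Letting $\rho\to\infty$, we bound $\int H^\theta u^2\dd\mu$ by a multiple of $\Qq[u]$ plus the integral of $u^2$ over the ball. Apply this to $u-c_u$ and use Poincar\'e's inequality on the ball.
\end{proof}

\section{Test functions for the Schur complement}\label{sec:test}

This section is devoted to the following result.

\begin{prop}\label{prop:test}
Let $T_1=T_N$. For every large $E$ there is an even, non-negative Lipschitz function $f_E$, supported in $\{E/C\le H\le CE\}$, such that
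\[
\|f_E\|=1,\qquad \sup f_E\le\e^{CE},\qquad\|\nb f_E\|^2\lesssim E^\theta,\qquad\|Xf_E\|\lesssim E^{\theta-1}.
\]
\end{prop}

We write $E=\alpha^{2k}$ and fix a site $m$ with $d_m=n$. A hat denotes the vector of components with $j\ne m$. All constants are independent of $\alpha$, which is assumed large.

\subsection{Breathers}

\begin{lem}\label{lem:breather}
The equation $\ddot q=-\nabla U(q)$ has a solution $\bar q$ with period $\tau\asymp\alpha^{1-k}$ such that $\dot{\bar q}(0)=0$, $\max|\bar q_m|=\alpha$ and, at all times,
\[
\tau|\dot{\bar q}_m|+\tau^2|\ddot{\bar q}_m|\asymp\alpha,\qquad|\bar q_j|\lesssim\tau^2\alpha,\quad j\ne m .
\]
\end{lem}

\begin{proof}
Let $\tau_0=\alpha^{1-k}$ and $r=C_1\tau_0^2\alpha$. Consider the solution with $q_m(0)=\alpha$, $\hat q(0)=y$, $|y|\le r$, and $\dot q(0)=0$. Conservation of energy gives $|q|\lesssim\alpha$. Hence $z(s)=q_m(\tau_0s)/\alpha$ satisfies
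\[
cz^{2k-1}-o(1)\le-z''\le C\qquad\text{while }0\le z\le1 .
\]
So $z$ decreases to $1/2$ with acceleration of order one, and from there to $0$ with speed of order one. The first zero $t_*\asymp\tau_0$ of $q_m$ is thus transversal and depends continuously on $y$. The constants so far do not depend on $C_1$.

As long as $|\hat q|\le2r$ and $t\le t_*$, the equations for $j\ne m$ give
\[
|\hat q(t)-y|\lesssim\tau_0^2\big(\alpha+r(1+r)^{2k-2}\big)=\tau_0^2\alpha+o(r).
\]
For large $C_1$, it follows that $|\hat q(t)-y|\le r/2$ on $[0,t_*]$. By Brouwer's theorem, $y\mapsto y-\hat q(t_*)$ has a fixed point, for which $q(t_*)=0$. As $U$ is even, this solution is even about $0$ and odd about $t_*$. It therefore has period $\tau=4t_*$ and the stated properties.
\end{proof}

We pass to the variables $s=t/\tau$ and $x=(q,v)$, $v=\tau p$. The motion is then the flow $\phi_s$ of
\[
h=\tfrac12|v|^2+F(q)=\tau^2H,\qquad F=\tau^2U,
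\]
and the breather becomes a $1$-periodic orbit $\bar x(s)$. With $\nabla_j=(\partial_{q_j},\partial_{v_j})$, Lemma~\ref{lem:breather} and the equations of motion give
\begin{equation}\label{eq:orbit}
h(\bar x)\asymp\alpha^2,\qquad|\nabla_mh(\bar x)|\asymp\alpha,\qquad|\nabla_jh(\bar x)|\lesssim\tau^2\alpha,\quad j\ne m .
\end{equation}
For $|q|\lesssim\alpha$, each derivative of $F$ of order at least two is bounded uniformly in $\alpha$. So is each derivative of $\phi_s$ in $x$ of order at least one, for bounded $s$ and $h\lesssim\alpha^2$.

Since $\tau^2(\tau^2\alpha)^{2k-2}\asymp\tau^{4k-4}$, we can fix $\sigma>0$ so small that $R=\alpha^\sigma$ satisfies
\begin{equation}\label{eq:R}
\tau R^{2k+5}\lesssim1,\qquad\tau^2(\tau^2\alpha+R)^{2k-2}\lesssim R^{-5}.
\end{equation}
For a displacement $w=(y,\eta)$ in the variables $(q,v)$, let $w_m=(y_m,\eta_m)$ and
\[
|w|_\diamond=\max\Big\{\frac{|\hat y|}R,\frac{|\hat\eta|}{\tau R},\frac{|w_m|}\tau\Big\},\qquad\Tt=\{\bar x(s_0)+w:\ s_0\in\R,\ |w|_\diamond\le2\}.
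\]
Below, $x=\bar x(s_0)+w$ with $|w|_\diamond\le2$, and $s$ stays in an arbitrary fixed interval, on which the constants may depend. The difference $w(s)=\phi_s(x)-\bar x(s_0+s)$ satisfies $|w(s)|\lesssim|w|\lesssim R$. By \eqref{eq:R}, at points within distance $O(R)$ of the breather,
\begin{equation}\label{eq:Hess}
\text{all entries of $\nabla^2F$ except $F_{mm}$ are $O(R^{-5})$}.
\end{equation}
The equations of motion then give
\begin{equation}\label{eq:slow}
|\hat y(s)-\hat y|+|\hat\eta(s)|+|w_m(s)|\lesssim R^{-4}.
\end{equation}

\subsection{Finite differences along the period map}

Let $\Psi=\phi_1$. For functions and differential forms, we write $\Delta f=\Psi^*f-f$.

\begin{lem}\label{lem:diff}
At the points of $\phi_s(\Tt)$, the coordinate functions satisfy
\[
|\Delta^lx|\le C_lR^{-l},\qquad|\Delta^l\mathrm dx|\le C_lR^{1-l},\qquad l\ge1 .
\]
\end{lem}

\begin{proof}
Let $x_0$ be such a point and $\mathsf N=\mathrm d\Psi(x_0)-1$. We claim that
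\begin{equation}\label{eq:nil}
|\Psi(x_0)-x_0|+\|\mathsf N^2\|\lesssim R^{-4}.
\end{equation}
The first bound is contained in \eqref{eq:slow}. By \eqref{eq:Hess} and \eqref{eq:slow}, the matrix $\mathrm d\Psi(x_0)$ is block diagonal up to $O(R^{-4})$. The blocks for $j\ne m$ are $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and the block for $m$ is a monodromy matrix $\mathsf B$ of $\zeta''+F_{mm}(\bar q)\zeta=0$. By \eqref{eq:orbit}, the periodic function $\bar v_m/\alpha$ solves this equation up to $O(\tau^2)$ and has Cauchy data of size $\asymp1$. As $\mathsf B$ is bounded and $\det\mathsf B=1$, we get $2-\tr\mathsf B=\det(\mathsf B-1)=O(\tau^2)$. Now $(\mathsf B-1)^2=(\tr\mathsf B-2)\mathsf B$ proves \eqref{eq:nil}.

Introduce the norm $|\xi|_*^2=|\xi|^2+R^2|\mathsf N\xi|^2$. Then $|\xi|\le|\xi|_*\lesssim R|\xi|$, and \eqref{eq:nil} gives $|\mathsf N\xi|_*\lesssim R^{-1}|\xi|_*$. With respect to this norm, the map
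\[
\xi\mapsto R^2\big(\Psi(x_0+R^{-2}\xi)-x_0\big)
\]
differs from the identity by $O(R^{-1})$ in every $C^r$ on the unit ball. Indeed, its value at zero is $O(R^{-1})$ by \eqref{eq:nil}, its derivative at zero is $1+\mathsf N$, and its derivatives of order $i\ge2$ are $O(R^{3-2i})$. In the variable $\xi$, the operator $\Delta$ therefore maps $C^{r+1}$ on a ball to $C^r$ on a smaller ball with norm $O(R^{-1})$. We apply it $l$ times to $x-x_0=R^{-2}\xi$ and return to the variable $x$.
\end{proof}

Let $M$ be a large integer, on which constants may depend. We call a quantity \emph{negligible} if it is $O(\alpha^CR^{-M})$ with an exponent $C$ independent of $M$. By choosing $M$ large, such terms can be made smaller than any prescribed power of $\alpha$. Set
\[
D_1=\sum_{l=1}^M\frac{(-1)^{l-1}}l\Delta^{l-1},\qquad D=D_1\Delta .
\]
For a sequence $z_0,\dots,z_M$, with $\Delta$ the forward difference, $Dz$ is the derivative at zero of its interpolation polynomial $P(r)=\sum_{l=0}^M\binom rl\Delta^lz$.

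The operator $D$ obeys an approximate chain rule. Suppose that $|\Delta^lz|\lesssim R^{-l}$ for $1\le l\le M$, and that the derivatives of $\Phi$ of orders $1,\dots,M+1$ are $O(\alpha)$ near $z_0$. Then $P^{(l)}=O(R^{-l})$ on $[0,M]$ for $l\ge1$, and hence $(\Phi\circ P)^{(M+1)}=O(\alpha R^{-M-1})$. Since $D$ is exact on polynomials of degree $M$,
\begin{equation}\label{eq:chain}
D(\Phi(z))=\mathrm d\Phi(z_0)Dz+O(\alpha R^{-M-1}).
\end{equation}

\subsection{An almost conserved quantity}

Define smooth functions on $\R^{2N}$ by
\[
I=\int_0^1\big(\tfrac12|v|^2-F(q)\big)\circ\phi_s\dd s,\qquad G=v\cdot Dq-D_1I,\qquad A=\tau^{-2}(h-G).
\]
On the breather $Dq=0$ and $I$ is constant. So $G$, $A$ and $H$ take constant values $\bar G$, $\bar A$ and $\bar H$ there.

\begin{lem}\label{lem:A}
For large $M$, the following holds at $x=\bar x(s_0)+w$, $|w|_\diamond\le2$.
\begin{enumerate}
\item $XA$ is negligible, and so is $\mathrm dG-(Dq\cdot\mathrm dv-Dv\cdot\mathrm dq)$.
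\item $|\nb A|^2\lesssim E^\theta$.
\item $\tau^{-2}(G-\bar G)\ge c\big(|\hat y|^2+\tau^{-2}|\hat\eta|^2\big)-C$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The first variation of the action is $\mathrm dI=\Delta(v\cdot\mathrm dq)$. Thus
\[
\mathrm dG=Dq\cdot\mathrm dv+v\cdot D\mathrm dq-D(v\cdot\mathrm dq).
\]
By Lemma~\ref{lem:diff}, we may apply \eqref{eq:chain} to the sequence $(\Psi^l(x),R^{-1}\mathrm d\Psi^l(x)e)$ for any unit vector $e$. It shows that $D(v\cdot\mathrm dq)=Dv\cdot\mathrm dq+v\cdot D\mathrm dq$ up to a negligible error, which gives the formula for $\mathrm dG$. Up to negligible errors, the derivative of $G$ along $\phi_s$ is then $-\mathrm dh(Dx)$, which equals $-Dh=0$ by \eqref{eq:chain}. This proves the claim on $XA$.

(ii) Let $g(s)=(v-Dq)(\phi_s(x))$, so that $|g|\lesssim\alpha$. By (i), $\partial_bA=\tau^{-1}g_b(0)$ up to a negligible error. By \eqref{eq:chain} with $\Phi=\nabla F$,
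\begin{equation}\label{eq:lin}
g''+\nabla^2F(q(s))g\quad\text{is negligible.}
\end{equation}
As $D$ is exact on polynomials of degree $M$, Taylor's formula gives
\[
g(s)=\int_0^M\nu(r)q^{(M+1)}(s+r)\dd r
\]
with a bounded function $\nu$ depending only on $M$. Averaging $M+1$ times over $[s,s+1]$ turns $q^{(M+1)}$ into $\Delta^{M+1}q$, which is negligible. Therefore each real function $g_j$ takes a negligible value in $[s,s+M+1]$, and another one in $[s+M+2,s+2M+3]$. Comparing $g_j$ with the affine function through these two values, we obtain
\[
|g_j(s)|\lesssim\sup_{[s,s+2M+3]}|g_j''|+\text{negligible}.
\]
Let $N_i(\ell)$ be the maximum of $|g_j(s)|$ over $|j-m|\ge i$ and $0\le s\le\ell$. The off-diagonal entries of $\nabla^2F$ are $-\tau^2$ for neighbours and zero otherwise. Hence \eqref{eq:Hess} and \eqref{eq:lin} yield, for $1\le i\le n$,
\[
N_i(\ell)\lesssim R^{-5}N_i(\ell+2M+3)+\tau^2N_{i-1}(\ell+2M+3)+\text{negligible}.
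\]
After $M$ iterations the first term is negligible. Induction on $i$ gives $N_i(\ell)\lesssim\tau^{2i}\alpha$ for every fixed $\ell$. Both baths satisfy $|b-m|\ge n$, so
\[
|\nb A|\lesssim\tau^{2n-1}\alpha\asymp\alpha^{k-2n(k-1)}=E^{\theta/2}.
\]

(iii) Since the breather is periodic, $Dx=Dw$, where $D$ acts on the sequence $w(0),\dots,w(M)$. By (i), up to a negligible error,
\begin{equation}\label{eq:ray}
G(x)-\bar G=\int_0^1B(\lambda w)\frac{\mathrm d\lambda}\lambda,\qquad B(w)=\sum_j\big(\eta_jDy_j-y_jD\eta_j\big).
\end{equation}
Here $y_j$ and $\eta_j$ without argument denote initial values. We shift time so that $s_0=0$. For $j\ne m$, put
\begin{align*}
f_j(s,r)&=\tau^2\big(V'(\bar q_j(s)+r)-V'(\bar q_j(s))\big),&\bar f_j&=\int_0^1f_j(s,y_j)\dd s,\\
\mu_j&=\tau^2\int_0^1(1+|\bar q_j(s)|+|y_j|)^{2k-2}\dd s,&e_j&=\mu_j(|y_j|+|\eta_j|)+\tau^2|w| .
\end{align*}
Then $\mu_j\lesssim R^{-5}$ and $\eta_j'(s)=-f_j(s,y_j(s))+O(\tau^2|w|)$. By \eqref{eq:slow}, with suprema taken over $[0,M]$,
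\[
\int_0^M|f_j(s,y_j)|\dd s\lesssim\mu_j|y_j|,\qquad\int_0^M|f_j(s,y_j(s))-f_j(s,y_j)|\dd s\lesssim\mu_j\sup|y_j(s)-y_j| .
\]
It follows that $\sup|\eta_j(s)-\eta_j|\lesssim e_j$ and $\sup|y_j(s)-y_j|\lesssim|\eta_j|+e_j$. As $f_j$ is $1$-periodic in $s$ and $D$ is exact on affine functions,
\[
Dy_j=\eta_j+O(e_j),\qquad D\eta_j=-\bar f_j+O\big(\mu_j(|\eta_j|+e_j)+\tau^2|w|\big).
\]
The $j$-th term of $B(w)$ thus equals
\[
\eta_j^2+y_j\bar f_j+O\big(\mu_j^{1/2}(\eta_j^2+\mu_jy_j^2)+\tau^2|w|^2\big).
\]
Assumption~\ref{asm} and the bound $\int_0^1|u+ry|^{2k-2}\dd r\gtrsim(|u|+|y|)^{2k-2}$ imply
\[
y_j\bar f_j\ge c\mu_jy_j^2-C\tau^2y_j^2 .
\]
Moreover, $|w_m(s)|\lesssim|w_m|+\tau^2|w|$, so the $m$-th term of $B(w)$ is $O(|w_m|^2+\tau^2|w|^2)$. Using $\mu_j\ge\tau^2|y_j|^{2k-2}$, we arrive at
\[
B(w)\ge c|\hat\eta|^2+c\tau^2|\hat y|^{2k}-C\tau^2|\hat y|^2-C|w_m|^2 .
\]
We apply this to $\lambda w$ and insert it in \eqref{eq:ray}. Since $|w_m|\le2\tau$ and $k>1$, the claim follows.
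\end{proof}

\subsection{Proof of Proposition~\ref{prop:test}}

Let $\varrho(x)$ be the distance from $x$ to the breather in the norm $|\cdot|_\diamond$, and let
\[
f=\chi(2\varrho)\,\e^{-\beta|A-\bar A|}.
\]
This function is Lipschitz and supported in $\{\varrho\le1\}\subset\Tt$, where $H\asymp E$. Since $H=A+\tau^{-2}G$,
\[
\e^{-2\beta|A-\bar A|}\e^{-\beta(H-\bar H)}\le\e^{-\beta\Theta},\qquad\Theta=\tau^{-2}(G-\bar G)+|A-\bar A| .
\]
We claim that
\begin{equation}\label{eq:barrier}
\Theta\gtrsim R^2\qquad\text{on }\{1/2\le\varrho\le1\}.
\end{equation}

Let $x$ be in this set and write $x=\bar x(s)+w$ with $|w|_\diamond\le1$. The plane curve $\bar x_m$ has speed $\asymp\alpha$ and acceleration $O(\alpha)$. So $|x_m-\bar x_m(\cdot)|$ has a local minimum, of value at most $\tau$, at some $s_0=s+O(\tau/\alpha)$. By \eqref{eq:orbit}, replacing $s$ by $s_0$ changes the other components of $w$ by $O(\tau^3)$. We may thus assume that $1/2\le|w|_\diamond\le2$ and that $w_m$ is orthogonal to $\bar x_m'(s_0)$, hence parallel to $\nabla_mh(\bar x(s_0))$.

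If $|\hat y|\ge R/2$ or $|\hat\eta|\ge\tau R/2$, then \eqref{eq:barrier} follows from Lemma~\ref{lem:A}~(iii). Otherwise $|w_m|\ge\tau/2$. Note that $(\tau^2\alpha)^{2k-2}\asymp\alpha^{(3-2k)(2k-2)}\le\alpha$. Taylor's formula, \eqref{eq:orbit} and \eqref{eq:R} therefore give
\[
|H-\bar H|\ge c\frac\alpha\tau-C\alpha R-CR^2(\tau^2\alpha+R)^{2k-2}\ge c\frac\alpha\tau-C\alpha R^{2k}\gtrsim R^2 .
\]
By Lemma~\ref{lem:A}~(iii) we have $\Theta\ge|H-\bar H|-C$, and \eqref{eq:barrier} is proved.

The volume of $\Tt$, and on $\Tt$ the sizes of $\nabla\varrho$, $\nabla A$, $\nabla H$ and $X$, are bounded by powers of $\alpha$. Integration over a ball of radius $\alpha^{-C}$ centred on the breather shows that $\|f\|^2\ge\alpha^{-C'}\e^{-\beta\bar H}$. By \eqref{eq:barrier}, the terms in $\|\nb f\|^2$ and $\|Xf\|^2$ in which the cut-off is differentiated are at most
\[
\alpha^C\e^{-cR^2}\e^{-\beta\bar H}.
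\]
This is smaller than any power of $\alpha$ times $\|f\|^2$. For large $M$, Lemma~\ref{lem:A}~(i) and~(ii) now give
\[
\|\nb f\|^2\lesssim E^\theta\|f\|^2,\qquad\|Xf\|\lesssim E^{\theta-1}\|f\| .
\]
Since $f\ge0$, these bounds persist for $f(q,p)+f(q,-p)$. Its normalisation is the required function $f_E$. \qed

\section{Proofs of the main results}\label{sec:proofs}

Recall that $\theta$ is positive, zero or negative according as $k<k_n$, $k=k_n$ or $k>k_n$.

\begin{proof}[Proof of Theorem~\ref{thm:eq}]
(i) Let $\theta>0$. By Lemma~\ref{lem:Poincare} and Rellich's theorem, the set $\{u:\|u\|^2+\Qq[u]\le1\}$ is relatively compact in $\Hh$. By Lemma~\ref{lem:int}, the operators $\int_r^{1/r}\e^{-t}P_t\dd t$ are therefore compact. They converge in norm to $(K+1)^{-1}$ as $r\to0$.

Let $\theta\le0$. The functions $f_E$ tend weakly to zero as $E\to\infty$, while Corollary~\ref{cor:Schur}~(i) and Proposition~\ref{prop:test} give
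\begin{equation}\label{eq:res}
\langle(K+1)^{-1}f_E,f_E\rangle\ge(1+CE^\theta)^{-1}.
\end{equation}
Hence the resolvent is not compact.

(ii) Let $\theta\ge0$ and $\mu(f)=0$. Then $\|P_sf\|^2\lesssim\Qq[P_sf]$ by Lemma~\ref{lem:Poincare}. Lemma~\ref{lem:int} yields
\[
\|P_{t+2}f\|^2\le\int_{t+1}^{t+2}\|P_sf\|^2\dd s\le C\big(\|P_tf\|^2-\|P_{t+2}f\|^2\big),
\]
which implies exponential decay.

Let $\theta<0$ and $u_E=(K+1)^{-1}f_E$. Then $\|u_E\|\le1$, and $\langle u_E,f_E\rangle\to1$ by \eqref{eq:res}. Thus $Ku_E=f_E-u_E\to0$. Since $\|u_E\|\to1$ and $u_E\to0$ weakly, we have $0\in\sigma_{\rm e2}(K)$. In particular, $K$ has no bounded inverse on functions of mean zero, which excludes exponential decay.

(iii) Here $\theta<0$ and $\kappa=1/(1-\theta)$. For the upper bound we use a weak Poincar\'e inequality, cf.\ \cite{RW}. If $\mu(u)=0$ and $|u|\le2$, then Lemma~\ref{lem:Poincare} gives
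\[
\|u\|^2\le\|u-c_u\|^2\lesssim E^{-\theta}\Qq[u]+\mu(H>E)\lesssim E^{-\theta}\Qq[u]+\e^{-\beta E/2},\qquad E\ge1 .
\]
For $|f|\le1$, the numbers $y_j=\|P_{2j}f-\mu(f)\|^2$ thus satisfy, by Lemma~\ref{lem:int},
\[
y_{j+1}\le CE^{-\theta}(y_j-y_{j+1})+C\e^{-\beta E/2}.
\]
It follows that $y_j\le4\e^{-cjE^\theta}+C\e^{-\beta E/2}$, and we choose $E=j^\kappa$.

For the lower bound we use a logarithmic transformation in the manner of \cite{DV}. Let $f=f_E$. There are $c_0>0$ and, for large $E$, a function $u\in\Coo$ such that $0\le u\le1$, $u=1$ on the support of $f$, and $\mu(u)\le\varepsilon:=\e^{-2c_0E}$. The function $g_t=\log(P_tu+\varepsilon)$ is smooth for $t>0$ and satisfies
\[
|g_t|\le2c_0E,\qquad\partial_tg_t=Xg_t-Lg_t+\sum_b\gamma_bT|\partial_bg_t|^2 .
\]
We integrate by parts and complete the square. By Proposition~\ref{prop:test},
\[
\frac{\mathrm d}{\mathrm dt}\int f^2g_t\dd\mu\ge-\|L^{1/2}f\|^2-4c_0E\|Xf\|\ge-C_0E^\theta .
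\]
As $g_0\ge0$ on the support of $f$, Jensen's inequality gives
\[
\int f^2(P_tu+\varepsilon)\dd\mu\ge\e^{-C_0E^\theta t}.
\]
Given a large $t$, choose $E$ such that $C_0E^\theta t=c_0E$, so that $E\asymp t^\kappa$. Then
\[
\e^{CE}\,\Pi(t)\ge\|f^2\|\,\|P_tu-\mu(u)\|\ge\e^{-c_0E}-2\e^{-2c_0E}\ge\tfrac12\e^{-c_0E}.
\]
This is the claim for large $t$. It extends to $t\ge1$ because $\Pi$ is non-increasing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ness}]
Uniqueness was recalled in the preliminaries.

(i) Take $\omega=\Lambda H^a$ and put $Z=\Gamma(\nabla H)$ and $p_{\rm b}=(p_1,p_N)$. By \eqref{eq:basic}, $|p|^2+H^{-2a}|\nabla U|^2\asymp H$ for large $H$. So \eqref{eq:Gamma} gives
\[
Z\lesssim H,\qquad\omega Z\ge cH^\theta-C .
\]
We apply Lemma~\ref{lem:Bochner} to $f=H$. Since $\Gamma(\nabla\Ll H)\lesssim|p_{\rm b}|^2$, Young's inequality yields $-\Ll Z\le C|p_{\rm b}|^2-\omega Z/4$. For small $\varepsilon>0$, the function $W=H-\varepsilon Z$ therefore satisfies
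\[
H/2\le W\le H,\qquad\Ll W\le C-c\big(|p_{\rm b}|^2+\omega Z\big).
\]
Differentiating $Z$, we find $|\partial_bZ|\lesssim|p_b|Z/H+Z^{1/2}$, and thus $|\nb W|^2\lesssim|p_{\rm b}|^2+Z$. Hence, for small $\delta>0$,
\[
\Ll\e^{\delta W}=\delta\e^{\delta W}\Big(\Ll W+\delta\sum_b\gamma_bT_b|\partial_bW|^2\Big)\le\delta\e^{\delta W}(C-cH^\theta)\le-\e^{\delta W}+C',
\]
where the last step uses $\theta>0$. By \cite[Thm.~6.1]{MT}, a drift condition $\Ll\Phi\le-\Phi+C'$ with $\Phi\ge1$ tending to infinity, together with the smallness of compact sets, gives an invariant probability measure $\pi$ such that $\Phi\in L^1(\pi)$ and $\|P_t(x,\cdot)-\pi\|_{\rm TV}\le C\Phi(x)\e^{-ct}$. We take $\Phi=\e^{\delta W}$.

(ii) Let $\mu$, $K$ and $\Vv$ refer to equilibrium at temperature $T=T_1$, while $\Ll$ and $P_t$ refer to the temperatures $T_1$ and $T_N$. Then
\[
\Ll=-K+\varepsilon\partial_{p_N}^2\quad\text{on }\Coo,\qquad\varepsilon=\gamma_N(T_N-T_1).
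\]
We have $\|\partial_{p_N}^*u\|^2=\|\partial_{p_N}u\|^2+\beta\|u\|^2$. Hence $(Bu)(\varphi)=\langle\partial_{p_N}^*u,\partial_{p_N}\varphi\rangle$ defines a bounded map $B:\Vv\to\Vv^*$ with $(Bu)(1)=0$. By Theorem~\ref{thm:eq}~(ii) and Corollary~\ref{cor:Schur}~(ii), the operator $(K^*)^{-1}B$ is bounded on $\Vv$. For small $|\varepsilon|$, the equation $u=1+\varepsilon(K^*)^{-1}Bu$ thus has a real solution $u\in\Vv$. It satisfies $\mu(u)=1$ and $\int u\,\Ll\varphi\dd\mu=0$ for all $\varphi\in\Coo$.

Applying this identity to $\chi_\rho P_t\varphi$ and integrating by parts, we obtain
\[
\frac{\mathrm d}{\mathrm dt}\int\chi_\rho\,u\,P_t\varphi\dd\mu=-\int P_t\varphi\,\Big(u\Ll\chi_\rho+2\sum_b\gamma_bT_b\,\partial_b^*(u\,\partial_b\chi_\rho)\Big)\dd\mu .
\]
The functions $\Ll\chi_\rho$, $\partial_b\chi_\rho$ and $\partial_b^2\chi_\rho$ are uniformly bounded and supported in $\{H\ge\rho\}$, while $u,\partial_b^*u\in L^1(\mu)$. So the right hand side tends to zero as $\rho\to\infty$, uniformly in $t$. Thus $u\mu$ is a non-zero invariant signed measure. Then $|u|\mu\le(|u|\mu)P_t$, and both sides have the same mass. Hence $|u|\mu$ is invariant, and it remains to normalise it.
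\end{proof}

\end{document}
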